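# The Heegard–Berger, broadcast and interference problems have no computable solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates the two-decoder Heegard–Berger rate-distortion function of a finite memoryless source to within any fixed number of bits. The same holds for the sum capacity of the two-receiver discrete memoryless broadcast channel, the sum capacity of the deterministic two-user interference channel, and the minimum sum rate of two-description coding. Hence none of these problems has a computable single-letter or finite-letter characterization. We also prove that the asymptotic value of a classical two-prover game under parallel repetition is uncomputable. All five results come from one reduction, which starts from the undecidability theorem for finite group actions of Bowen, Chapman, Lubotzky and Vidick. Independently of that theorem, we give an elementary counterexample to the tightness of the Heegard–Berger bound.

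## 1. Introduction

Alphabets are finite and logarithms are to base 2.

### 1.1 Previous results

In the Heegard–Berger problem [HB], an encoder observes $X^n$ and sends one message to two decoders. The decoders hold $Y^n$ and $Z^n$ respectively, and the triples $(X_t,Y_t,Z_t)$ are i.i.d. Let $R(D_1,D_2)$ be the least rate at which the average distortions can be brought arbitrarily close to, or below, $D_1$ and $D_2$. Heegard and Berger proved

$$R\le R_{\rm HB}:=\min\big[\max\{I(S_0;X|Y),I(S_0;X|Z)\}+I(S_1;X|S_0,Y)+I(S_2;X|S_0,Z)\big].\tag{1}$$

The minimum is over Markov chains $(S_0,S_1,S_2)-X-(Y,Z)$ for which functions of $(S_0,S_1,Y)$ and $(S_0,S_2,Z)$ meet the distortion constraints.

The bound is tight for degraded side information [HB] and, by Watanabe [Wa], for products of two oppositely degraded sources. Further classes were solved in [TOW, BZ, UW]. Whether (1) is always tight, and whether $R$ has any computable expression, have remained open [Wa, TOW].

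Watanabe's result was modeled on the broadcast channel [Co], where the corresponding question is central. The standard inner bound there is Marton's [Ma]. In 2026, Huang, Liu and Liu [HLL] showed that its two-letter extension can be strictly better. Nair, Xia and Yazdanpanah [NXY] had shown the same for the Han–Kobayashi bound [HK] on the interference channel. For two descriptions, the standard bounds are those of [EC, ZB]. These results leave open whether some other formula gives the true answer.

Undecidability is known for channels with memory [EP], and for exact questions about network coding and entropy in which the number of nodes or variables is unbounded [Li, KY]. Agarwal [Ag] asked whether approximating capacity is uncomputable for memoryless networks, and noted that the existence of a finite-letter formula is open even for the broadcast channel.

### 1.2 New results

**Theorem 1.** Given a Turing machine $\mathcal M$ and a positive integer $g$, one can compute each object below, with rational probabilities, and an integer $r$ depending on the object, such that:

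| Object | Quantity | $\mathcal M$ halts | $\mathcal M$ does not halt |
|---|---|---|---|
| Two-decoder Heegard–Berger problem | $R(0,0)$ | $\le r$ | $\ge r+g$ |
| Two-receiver broadcast channel | sum capacity | $\ge r$ | $\le r-g$ |
| Deterministic one-sided two-user interference channel | sum capacity | $\ge r$ | $\le r-g$ |
| Two-description problem | least sum rate at distortions $(0,0,0)$ | $\le r$ | $\ge r+g$ |
| Two-prover game $G$ with independent uniform questions | $-\lim_n\frac1n\log\mathrm{val}(G^n)$ | $\le r$ | $\ge r+g$ |

All sources and channels are memoryless, and all distortion measures are $\{0,1\}$-valued. Capacity is for independent private messages with vanishing average error. The value $\mathrm{val}(G^n)$ is the best classical probability of winning all $n$ parallel copies of $G$.

**Corollary 2.** Fix one of these five quantities and a constant $c$.

1. No algorithm approximates it to within $c$ on all instances.
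2. No algorithm lists, for every instance, a sequence of valid converse bounds that eventually comes within $c$ of the true value.

*Proof.* Take $g>2c$. The first algorithm would decide halting. The second would produce a bound excluding $r$ exactly when $\mathcal M$ does not halt, so non-halting would be recursively enumerable. ∎

Thus every bound that an algorithm can evaluate is off by arbitrarily many bits on some instances. This includes the Heegard–Berger, Marton and Han–Kobayashi bounds, whose auxiliary alphabets are bounded (see [GA] for Marton's). It also includes their $k$-letter extensions, with $k$ any computable function of the instance.

**Theorem 3.** There is a Heegard–Berger problem with $R_{\rm HB}(0,0)>R(0,0)+1/4$.

Theorem 1 uses one deep external result, stated as Theorem A in Section 4. Theorem 3 does not use it.

Our alphabets are very large and grow with $\mathcal M$. We make no claim about fixed alphabet sizes or Gaussian models, and we do not exhibit a single channel whose capacity is an uncomputable real.

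### 1.3 Method

Two parties each feed one argument per time step into a random-looking Boolean function. New arguments produce about one new bit of entropy, while repeating the arguments of another time step produces none. This mechanism is adapted from the parallel repetition counterexample of Feige and Verbitsky [FV].

We show that it lets two parties enforce arbitrarily many functional dependencies between blocks (Section 5). We then design dependencies whose large solution sets must come from permutations of the time axis with prescribed local behavior (Section 4). Whether such permutations exist is undecidable.

## 2. One quantity behind all five problems

A *kernel* consists of surjections $y:\mathcal U\to\mathcal Y$ and $z:\mathcal V\to\mathcal Z$, with $|\mathcal U|\ge2$, and a map $f:\mathcal U\times\mathcal V\to\{0,1\}^d$, with $d\ge1$. Put $L=\log|\mathcal Y||\mathcal Z|$. Maps act on sequences letter by letter.

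For arbitrarily correlated $U^n,V^n$, write $Y^n=y(U^n)$, $Z^n=z(V^n)$ and $F^n=f(U^n,V^n)$. Define

$$\mathrm{cost}(U^n,V^n)=nL-H(Y^n)-H(Z^n)+I(U^n;V^n,F^n).\tag{2}$$

Let $\gamma$ be the infimum of $\mathrm{cost}/n$ over all $n$ and all joint laws.

A *scheme of rate $J$* consists of a length $n$ and two maps $Y^n\mapsto U^n$ and $Z^n\mapsto V^n$, defined on all of $\mathcal Y^n$ and $\mathcal Z^n$. We require that $y(U^n)=Y^n$, that $z(V^n)=Z^n$, and that $F^n$ always lies in a fixed linear subspace of $\{0,1\}^{dn}$ of dimension at most $Jn$.

**Theorem 4.** Given $\mathcal M$ and $g$, one can compute an integer $J$ and a kernel with integer $L$ such that:

- if $\mathcal M$ halts, there is a scheme of rate $J$;
- otherwise, $\gamma\ge J+g$.

Theorem 4 is proved in Section 5. In this section we convert any kernel into the five objects. In each case a scheme gives an achievability bound in terms of $J$, and a converse gives the same expression in terms of $\gamma$, up to at most 6 bits. Theorem 1 therefore follows from Theorem 4 applied with $g+6$.

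In the converses, $o(n)/n$ tends to zero with the error probability or distortion.

### 2.1 The interference channel

Sender 1 inputs $u$. Sender 2 inputs $(v,p)$ with $p\in\{0,1\}^d$. Receiver 1 sees $y(u)$, and receiver 2 sees $(z(v),\,p\oplus f(u,v))$.

Given a scheme, sender 1 conveys an arbitrary $Y^n$. Sender 2 conveys an arbitrary $Z^n$ and, through $P^n$, a coset of the subspace containing $F^n$. So $C_{\rm sum}\ge L+d-J$.

Conversely, in any code $U^n$ is independent of $(V^n,P^n)$. Fano's inequality gives

$$nR_1\le H(Y^n)+o(n),\qquad nR_2\le H(Z^n)+nd-H(F^n|V^n)+o(n).$$

By independence, $H(F^n|V^n)=I(U^n;V^n,F^n)$. Hence $C_{\rm sum}\le L+d-\gamma$.

### 2.2 The game

The questions $Y,Z$ are independent and uniform. The answers are $u$ and $(v,e)$. The players win if $y(u)=Y$, $z(v)=Z$ and $e=f(u,v)$.

Using a scheme and guessing $F^n$ wins with probability at least $2^{-Jn}$. By supermultiplicativity, the exponent in Theorem 1 is at most $J$.

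Conversely, let a deterministic strategy win with probability $p>0$. Conditioned on winning, its cost is $nL-H(Y^n,Z^n)=-\log p$. So the exponent is at least $\gamma$.

### 2.3 The broadcast channel

Let $\mathcal U$ have $a\ge2$ elements and let $b\ge4(\log a)^2$ be an integer. The *table channel* takes $(u,p)\in\mathcal U\times\{0,1\}^b$. It outputs a table $W:\mathcal U\to\{0,1\}^b$ with $W(u)=p$ and all other entries independent and uniform.

**Lemma 5.** For every input law, $H(U|W)\le 2+I(U,P;W)/\log a$.

*Proof.* Call $(u,p)$ heavy if its probability is at least $2^{-b/2}$. Guess $U$ to be any $u$ for which $(u,W(u))$ is heavy.

By Markov's inequality, the true pair fails to be heavy with probability at most $2H(U,P)/b$. There are at most $2^{b/2}$ heavy pairs, so a false one appears with probability at most $2^{-b/2}$. Also $H(U,P)\le I(U,P;W)+\log a$. Fano's inequality gives

$$H(U|W)\le1+\log a\,\Big(\tfrac2b\big(I(U,P;W)+\log a\big)+2^{-b/2}\Big),$$

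which implies the claim. ∎

The broadcast channel has input $(u,v,p,p')$.

- Receiver 1 sees $y(u)$ and the output $W$ of a table channel with input $(u,p)$.
- Receiver 2 sees $z(v)$ and the output of a table channel indexed by $\mathcal V\times\{0,1\}^d$, with input $((v,f(u,v)),p')$.

Take $b$ large enough for Lemma 5 to apply to both tables.

*Achievability.* For any auxiliaries $A_1,A_2$ jointly distributed with the input, Marton's theorem [Ma] achieves the sum rate $I(A_1;\text{output}_1)+I(A_2;\text{output}_2)-I(A_1;A_2)$. Apply it to $n$-blocks. Run the scheme with $Y^n,Z^n,P^n,P'^n$ independent and uniform, and set $A_1=(U^n,P^n)$ and $A_2=(V^n,F^n,P'^n)$. The first two terms sum to $n(L+2b)$, and the third is at most $H(F^n)\le Jn$. So $C_{\rm sum}\ge L+2b-J$.

*Converse.* For a code with messages $M_1,M_2$, put

$$\Lambda=H(W^n|M_1)-n(a-1)b=\sum_t I(U_t,P_t;W_t|M_1,W^{t-1}).$$

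Lemma 5, applied conditionally, gives

$$H(U^n|M_1,W^n)\le\sum_tH(U_t|M_1,W^t)\le2n+\Lambda/\log a .$$

Since $\Lambda\ge I(U^n;W^n|M_1)$, we get $\Lambda\ge H(U^n|M_1)-3n$ if $\Lambda\le n\log a$. If $\Lambda>n\log a$, that inequality is trivial. Therefore

$$I(M_1;Y^n,W^n)\le H(Y^n)+nb-\Lambda\le H(Y^n)+nb-H(U^n|M_1)+3n.$$

The same holds for receiver 2, with $Z^n$ and $(V^n,F^n)$ in place of $Y^n$ and $U^n$. Since the messages are independent,

$$H(U^n|M_1)+H(V^n,F^n|M_2)\ge I(U^n;V^n,F^n).$$

Adding the bounds and using Fano's inequality gives $C_{\rm sum}\le L+2b-\gamma+6$.

### 2.4 The Heegard–Berger problem

From now on put $b=d+4$ and $\tau=\log(17/16)<0.09$. Let $E^n\in(\{0,1\}^d)^n$ and $S$ be jointly distributed with $(U^n,V^n)$, and let $\theta=\frac1n\sum_t\Pr[E_t\ne F_t]$. Then

$$I(U^n;V^n,E^n|S)\ge I(U^n;V^n,F^n|S)-n(b\theta+\tau).\tag{3}$$

Indeed, the two informations differ by at most $\sum_tH(E_t\oplus F_t)$. Bound each term by Gibbs' inequality, with weight 1 on zero and weight $2^{-b}$ on each nonzero string.

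Call the elements of $\mathcal U\times\mathcal V\times\{0,1\}^d$ cells, and define

$$\mathrm{Row}(u)=\{(u,v,f(u,v)):v\in\mathcal V\},\qquad \mathrm{Col}(v,e)=\{(u,v,e):u\in\mathcal U\}.$$

These sets share one cell if $e=f(u,v)$ and are disjoint otherwise.

The source is a uniform triple $X=(Y,Z,W)$, where $W$ assigns $b$ bits to each cell.

- Decoder 1 holds $Y$. It outputs some $u$ and values on $\mathrm{Row}(u)$. Its distortion is 0 if $y(u)=Y$ and the values agree with $W$, and 1 otherwise.
- Decoder 2 holds $Z$. It outputs some $(v,e)$ and values on $\mathrm{Col}(v,e)$. Its distortion is 0 if $z(v)=Z$ and the values agree with $W$, and 1 otherwise.

Put $R_0=b(|\mathcal U|+|\mathcal V|-1)$.

*Achievability.* Run a scheme on $Y^n,Z^n$. Let $\hat W_t$ equal $W_t$ on $\mathrm{Row}(U_t)\cup\mathrm{Col}(V_t,F_t)$ and be fresh uniform noise elsewhere. For $S_0=(F^n,\hat W^n)$,

$$I(S_0;X^n)\le H(F^n)+I(\hat W^n;X^n)\le n(J+R_0).$$

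Each decoder attains distortion 0 from $S_0$ and its side information. Applying (1) to $n$-blocks, with $S_1,S_2$ constant, gives $R(0,0)\le R_0+J$.

*Converse.* Let $M$ be the message, and let $U^n$ and $(V^n,E^n)$ be the indices output by the decoders. We may assume $y(U^n)=Y^n$ and $z(V^n)=Z^n$, since each decoder can enforce this without increasing its distortion.

Correct outputs at time $t$ specify $R_0$ bits of $W_t$, and $b$ more if $E_t\ne F_t$. Conditioning on the indicator of correctness at each $t$ gives

$$I(M;W^n|Y^n,Z^n)\ge n(R_0+b\theta)-o(n).$$

Given $M$, the decoders' outputs are functions of $Y^n$ and $Z^n$ respectively. By data processing, (3), and the definition of $\gamma$ for each value of $M$,

$$I(M;Y^n,Z^n)=nL-H(Y^n|M)-H(Z^n|M)+I(Y^n;Z^n|M)\ge n(\gamma-b\theta-\tau).$$

Adding the two displays gives $R(0,0)\ge R_0+\gamma-\tau$.

### 2.5 Two descriptions

The source is a uniform tuple $X=(Y,Z,W,W')$. Here $W$ and $W'$ are tables of $b$-bit entries indexed by $\mathcal U$ and $\mathcal V\times\{0,1\}^d$. The outputs of distortion 0 are:

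- for side decoder 1, any $(u,W(u))$ with $y(u)=Y$;
- for side decoder 2, any $(v,e,W'(v,e))$ with $z(v)=Z$;
- for the central decoder, any $(u,v,W(u),W'(v,f(u,v)))$.

All other outputs have distortion 1.

Given a scheme, send $(Y^n,(W_t(U_t))_t)$ and $(Z^n,F^n,(W'_t(V_t,F_t))_t)$. The sum rate is at most $L+2b+J$.

Conversely, let $M_1,M_2$ be the descriptions, and let $U^n$ and $(V^n,E^n)$ be the side decoders' indices. Three correct outputs at time $t$ specify $Y_t$, $Z_t$ and two table entries. They specify at least three entries if $E_t\ne F_t$. Thus

$$H(M_1,M_2)\ge n(L+2b+b\theta)-o(n).$$

Fano's inequality gives $H(y(U^n))+H(z(V^n))\ge nL-o(n)$. So by (3),

$$I(M_1;M_2)\ge I(U^n;V^n,E^n)\ge n(\gamma-b\theta-\tau)-o(n).$$

Adding shows that the sum rate is at least $L+2b+\gamma-\tau$.

## 3. A hash function, and the proof of Theorem 3

The next lemma is an entropy form of the fact that random functions are two-source extractors [CG].

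**Lemma 6.** Given integers $\ell\ge m\ge2$, one can compute $\chi:\{0,1\}^{2m}\times\{0,1\}^{2\ell}\to\{0,1\}$ with the following property. Let $\alpha,\beta,S$ have any joint law. Let $\xi$ be a function of $(\alpha,S)$ with at most $2^r$ values, where $r\ge m$. Let $\zeta$ be a function of $(\beta,S)$ with at most $2^\ell$ values. Then

$$I(\alpha;\beta,\chi(\alpha,\beta)\mid S)\ge\frac{H(\xi|S)}r-3\Big(1-\frac{H(\zeta|S)}\ell\Big)-\frac{11+12\log\ell}m .$$

*Proof.* Put $\kappa=2\ell m^2$, so $\kappa\le2\ell^3\le2^{2\ell+1}$. For $a\in\{0,1\}^{2m}$, let $N(a)=\{(x,\chi(a,x)):x\in\{0,1\}^{2\ell}\}$. We choose $\chi$ so that

$$\sum_{a\in A}|N(a)\cap B|\le\kappa^2\big(\tfrac12+\tfrac1m\big)\quad\text{whenever }|A|=|B|=\kappa.\tag{4}$$

For random $\chi$, the left side has mean $\kappa^2/2$ and is a constant plus at most $\kappa^2$ independent fair bits. By Hoeffding's inequality, a given pair $A,B$ fails with probability at most $\exp(-4\ell\kappa)$. There are at most $2^{5\ell\kappa}$ pairs. So a suitable $\chi$ exists, and exhaustive search finds it.

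It suffices to treat constant $S$. Let $\nu$ be the law of $(\beta,\chi(\alpha,\beta))$, and let $\theta$ be the total mass of its atoms larger than $1/\kappa$. There are fewer than $\kappa$ such atoms, so

$$H(\zeta)\le1+\log\kappa+(1-\theta)\ell .$$

The rest of $\nu$ is dominated by a probability law $\nu'$ whose atoms are all at most $1/\kappa$. Such a law is a mixture of uniform laws on sets of size $\kappa$. By (4), fewer than $\kappa$ values $a$ satisfy $\nu'(N(a))>\frac12+\frac1m$. Let $p$ be the probability that $\alpha$ is not one of them. Then

$$H(\xi)\le1+\log\kappa+pr .$$

Given $\alpha=a$, the pair $(\beta,\chi(\alpha,\beta))$ lies in $N(a)$. Hence

$$I(\alpha;\beta,\chi(\alpha,\beta))\ge\mathbb E[-\log\nu(N(\alpha))]\ge-p\log\big(\tfrac12+\tfrac1m+\theta\big)\ge p-\tfrac3m-3\theta .$$

Combine the three displays, using $\log\kappa\le1+3\log\ell$. ∎

**Proof of Theorem 3.** Take $\ell=m=1024$ and $\mathcal U=\mathcal V=\{1,2\}\times\{0,1\}^{2m}$. Let $y(i,\alpha)$ be the $i$-th half of $\alpha$, let $z(i',\beta)$ be the $i'$-th half of $\beta$, and let $f=\chi(\alpha,\beta)$. Use the source of Section 2.4.

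For $n=2$, set $U_t=(t,(Y_1,Y_2))$ and $V_t=(t,(Z_1,Z_2))$. Then $F_1=F_2$, so this is a scheme of rate $1/2$. Thus $R(0,0)\le R_0+1/2$.

Now take auxiliaries in (1) that achieve zero distortion. We may assume that $S_1,S_2$ are independent given $(S_0,X)$, since this changes neither the objective nor the distortions. Put

$$A_1=(S_1,Y),\qquad A_2=(S_2,Z),\qquad \mu=I(S_0;Y)+I(S_0;Z).$$

Bounding the maximum in (1) by the average shows that the objective is at least

$$\begin{aligned}&I(S_0;X)-\mu/2+I(A_1;X|S_0)+I(A_2;X|S_0)-H(Y|S_0)-H(Z|S_0)\\&\qquad=I(S_0,A_1,A_2;X)-L+I(A_1;A_2|S_0)+\mu/2 .\end{aligned}$$

Let $U=(i,\alpha)$, $V=(i',\beta)$ and $E$ be the output indices, and let $\theta=\Pr[E\ne F]$. Counting the bits that correct outputs specify gives $I(S_0,A_1,A_2;X)\ge L+R_0+b\theta$. By (3) and the chain rule,

$$I(A_1;A_2|S_0)\ge I(\alpha;\beta,F|S_0,i,i')-b\theta-\tau .$$

Apply Lemma 6 with $\xi=Y$, $\zeta=Z$ and $r=m$. Conditioning on $(i,i')$ costs each entropy at most 2 bits, so

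$$I(\alpha;\beta,F|S_0,i,i')\ge1-(3\mu+139)/1024 .$$

Therefore $R_{\rm HB}(0,0)\ge R_0+1-\tau-139/1024>R_0+3/4$. ∎

## 4. From permutations to functional dependencies

### 4.1 The undecidable problem

Let $\mathcal K$ be a finite subset of the free group on a finite nonempty set $\Sigma$, and let $\mathcal D$ be a family of subsets of $\mathcal K$. In an action $w\mapsto\pi_w$ of the free group on a finite nonempty set, the *pattern* of a point $t$ is $\{w\in\mathcal K:\pi_w(t)=t\}$. Call $t$ *good* if its pattern is in $\mathcal D$.

**Theorem A** ([BCLV, Theorems 7.3 and 7.4], [BCV]). Given $\mathcal M$, one can compute $\Sigma,\mathcal K,\mathcal D$ and a rational $\lambda\in(0,1]$ such that:

- if $\mathcal M$ halts, some finite action has only good points;
- otherwise, in every finite action at least a $\lambda$ fraction of the points are not good.

Those papers, which build on $\mathrm{MIP}^*=\mathrm{RE}$ [JNVWY], state this for a *subgroup test*: a distribution on finitely many conditions on patterns. Their test has a perfect finitely described strategy in the first case and sofic value at most $1-\lambda$ in the second. Requiring all conditions of positive probability at once gives the form above.

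Enlarge $\mathcal K$ so that it contains the identity $1$ and every $s^{\pm1}$, and is closed under prefixes of reduced words. Replace $\mathcal D$ by the family of sets whose intersection with the old $\mathcal K$ was allowed. Finally, add to $\mathcal D$ one set $\{1,s\}$. This set is never a pattern, so Theorem A still holds, and $\mathcal D$ now has a member containing $1$.

### 4.2 The dependencies

Fix $h$ with $2^h>2|\mathcal K|$. A *letter* is a tuple

$$a=\big(p,\ (o_s)_{s\in\Sigma},\ (r_w)_{w\in\mathcal K},\ (c_w)_{w\in\mathcal K}\big),$$

where $p,o_s,r_w$ are bits and $c_w\in\{0,1\}^h$, subject to

$$D(a):=\{w:c_w=c_1\}\in\mathcal D,\qquad r_w=r_1\ \text{ for all }w\in D(a).\tag{5}$$

Let $\mathcal A$ be the set of letters. The *type* of $a$ is $(c_w)_w$, and its *question* is $q(a)=(p,r_1)$. Some type occurs, and every type that occurs does so with all four questions.

For $s\in\Sigma$, an *$s$-pair* is one of the following pairs of bit-valued functions on $\mathcal A$, where $w,ws\in\mathcal K$:

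- $(r_w,r_{ws})$;
- the $i$-th bits of $c_w$ and $c_{ws}$, for $1\le i\le h$;
- either of the above with both entries complemented.

The *dependencies* are the following ordered pairs $\varphi\to\psi$ of bit-valued functions on $\mathcal A$:

- **(D1)** $p\to o_s$ and $o_s\to p$, for each $s$;
- **(D2)** $r_1\to r_w$, for each $w$;
- **(D3)** $p\cdot\iota\to o_s\cdot\iota'$, for each $s$ and each $s$-pair $(\iota,\iota')$.

An *$\varepsilon$-solution of length $N$* is a set $\Omega\subseteq\mathcal A^N$ such that:

1. all members have the same sequence of types;
2. for each dependency, the sequence $\varphi(a)$ determines the sequence $\psi(a)$ among $a\in\Omega$;
3. $|q(\Omega)|\ge2^{(2-\varepsilon)N}$.

**Lemma 7.** If $\mathcal M$ halts, there are $n$ and a map $\Gamma:(\{0,1\}^2)^n\to\mathcal A^n$ with $q(\Gamma(Q))=Q$ and with type sequence independent of $Q$. Moreover, each dependency has a permutation $\sigma$ of $[n]$ such that $\psi(\Gamma(Q))=\varphi(\Gamma(Q))\circ\sigma$ for all $Q$.

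*Proof.* Take an action on $[n]$ with only good points. Join $t$ to $\pi_w(t)$ whenever $w\in\mathcal K$ and $\pi_w(t)\neq t$. This graph has degree at most $2|\mathcal K|$, so it has a proper coloring $c:[n]\to\{0,1\}^h$. For $Q=(P,R)$, set

$$p=P,\qquad o_s=P\circ\pi_s,\qquad r_w=R\circ\pi_w,\qquad c_w=c\circ\pi_w .$$

At position $t$, the set $D(a)$ is the pattern of $t$, so (5) holds. For (D1), (D2) and (D3), take $\sigma=\pi_s^{\pm1}$, $\pi_w$ and $\pi_s$ respectively. ∎

Fix $\delta$, the reciprocal of an integer, with $150(h+2)\,\delta\sum_{w\in\mathcal K}|w|<\lambda$. Put $\varepsilon=\delta^4$.

**Lemma 8.** If $\mathcal M$ does not halt, there is no $\varepsilon$-solution of length $N\ge\delta^{-2}$.

*Proof.* Let $\Omega$ be such a solution. We construct an action on $[N]$ that contradicts Theorem A.

Identify binary vectors with subsets of $[N]$, and write $\|x\|=|x|/N$. View $q(\Omega)$ as a bipartite graph on pairs $(P,R)$. By (D1), $o_s$ is an injective function of $P$. By (D2), every $r_w$ is a function of $R$.

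**Step 1: dependent random choice** (see [FS]). Put $k=\delta^{-2}$, so the graph has density at least $2^{-N/k^2}$. Choose $k$ independent uniform strings $P$. By convexity, their common neighborhood has expected size at least $2^{N-N/k}$.

Call a triple of strings $R$, repetitions allowed, bad if it has fewer than $2^{N-3N/k}$ common neighbors. A given bad triple lies in our random neighborhood with probability less than $2^{-3N}$. So the neighborhood contains at most one bad triple in expectation. Deleting a member of each, we obtain a set $\mathcal F$ with no bad triples and

$$|\mathcal F|\ge2^{N-N/k}-1\ge2^{N-2N/k}.$$

Let $\rho(x)$ be a point of $\mathcal F$ nearest to $x$. For uniform $x$, McDiarmid's inequality gives $\Pr[x\in\mathcal F]\le\exp(-2N(\mathbb E\|x\oplus\rho(x)\|)^2)$. Hence

$$\mathbb E\|x\oplus\rho(x)\|\le\delta.\tag{6}$$

**Step 2: Boolean operations are nearly preserved.** Fix $s$. Call $(S,S')$ *admissible* if it is the pair of sequences given by an $s$-pair at some $R\in\mathcal F$. We claim that for any three admissible pairs and any $\omega:\{0,1\}^3\to\{0,1\}$, applied coordinatewise,

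$$\big|\,\|\omega(S_1',S_2',S_3')\|-\|\omega(S_1,S_2,S_3)\|\,\big|\le\delta.\tag{7}$$

Let $P$ be uniform on the common neighbors of the three strings $R$ involved, and let $O$ be the corresponding sequence $o_s$. With $\eta=3N/k$ we have $H(O)=H(P)\ge N-\eta$. So for every $A\subseteq[N]$, both $H(P_A)$ and $H(O_A)$ are at least $|A|-\eta$.

Let $\Theta$ be the restriction of $O$ to $S_1'\cap S_2'\cap S_3'$. By (D3), $\Theta$ is a function of $P_{S_i}$ for each $i$. The set function $\phi(A)=H(\Theta,P_A)-|A|$ is submodular and at least $-\eta$, so

$$\phi(A\cap B)\le\phi(A)+\phi(B)+\eta .$$

Since $\phi(S_i)\le0$, we get $\phi(S_1\cap S_2\cap S_3)\le2\eta$. Therefore

$$|S_1'\cap S_2'\cap S_3'|\le H(\Theta)+\eta\le|S_1\cap S_2\cap S_3|+3\eta .$$

Admissible pairs are closed under complementation, so the same bound holds for all eight cells of the Venn diagram. Summing over the cells of $\omega$, and of $1-\omega$, bounds the left side of (7) by $72\delta^2\le\delta$.

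**Step 3: a linear map.** Let $\rho'(x)$ be the sequence $r_s$ at $R=\rho(x)$. Then $(\rho(x),\rho'(x))$ is admissible. For independent uniform $x,x'$, (6) and (7) give

$$\mathbb E\|\rho'(x)\oplus\rho'(x')\oplus\rho'(x\oplus x')\|\le4\delta .$$

The linearity test [BLR, BCHKS] says that the distance from a Boolean function to the nearest linear function is at most the probability that it violates additivity. Apply it to each coordinate of $\rho'$. We obtain an $\mathbb F_2$-linear map $G$ with $\mathbb E\|\rho'(x)\oplus Gx\|\le4\delta$.

For every fixed vector $v$, both $x$ and $x\oplus v$ are uniform. So

$$\mathbb E\|Gv\oplus\rho'(x)\oplus\rho'(x\oplus v)\|\le8\delta,\qquad\mathbb E\|v\oplus\rho(x)\oplus\rho(x\oplus v)\|\le2\delta .$$

Apply (7) to the XOR of the admissible pairs at $x$ and $x\oplus v$. Apply it again with $v=S$ and a third admissible pair $(S,S')$. This yields

$$\big|\,\|Gv\|-\|v\|\,\big|\le11\delta\ \text{ for all }v,\qquad\|S'\oplus GS\|\le11\delta\ \text{ for all admissible }(S,S').\tag{8}$$

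**Step 4: a permutation.** Taking $v$ to be all ones in (8) shows that at most $11\delta N$ rows of $G$ are zero.

Next let $v$ have independent Bernoulli$(1/4)$ entries, so that $\mathbb E\|Gv\|\le1/4+11\delta$. A row of weight one outputs 1 with probability $1/4$, and a heavier row does so with probability at least $3/8$. Hence at most $110\delta N$ rows have weight two or more.

So at least $(1-121\delta)N$ rows are unit vectors. Let $v$ be the set of coordinates they select. Then $\|Gv\|\ge1-121\delta$, and (8) gives $\|v\|\ge1-132\delta$. Choose one such row for each selected coordinate, and extend this matching to a permutation $\pi_s$ of $[N]$. By (8),

$$\|S'\oplus(S\circ\pi_s)\|\le143\delta\quad\text{for all admissible }(S,S').\tag{9}$$

**Step 5: most points are good.** The permutations $\pi_s$ define an action of the free group. Induct on $|w|$ using (9), read backwards for inverse letters. For each $w\in\mathcal K$:

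- at every $R\in\mathcal F$, the sequences $r_w$ and $R\circ\pi_w$ differ in at most $143|w|\delta N$ positions;
- the sequences $c_w$ and $c_1\circ\pi_w$ differ in at most $143h|w|\delta N$ positions.

Let $D_t\in\mathcal D$ be the set $D(a)$ determined by the type at position $t$. We compare it with the pattern of $t$. Fix $w\ne1$.

If $w\notin D_t$ but $\pi_w(t)=t$, then $c_w$ and $c_1\circ\pi_w$ differ at $t$. There are at most $143h|w|\delta N$ such $t$.

Let $B$ be the set of $t$ with $w\in D_t$ but $\pi_w(t)\ne t$. By (5), $r_w$ agrees with $R$ on $B$. Take $R=\rho(x)$ and use (6):

$$|B|/2=\mathbb E\,\#\{t\in B:x_t\ne x_{\pi_w(t)}\}\le(143|w|+2)\delta N .$$

Summing over $w$, all but a fraction $(143h+290)\delta\sum_w|w|<\lambda$ of the points $t$ have pattern $D_t$ and so are good. This contradicts Theorem A. ∎

## 5. Proof of Theorem 4

### 5.1 The kernel

Choose an integer $T\ge8(2g+3\log|\mathcal A|+1)/\varepsilon$. List every dependency $T$ times, obtaining $\varphi_j\to\psi_j$ for $1\le j\le J$. Put

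$$\eta_m=\frac{5(J+g)+52+24J\log m}{m}.$$

Choose an integer $m\ge\delta^{-2}$ so large that

$$(J+1)\eta_m\le\tfrac12,\qquad2(J+g)+2+\log|\mathcal A|\le\varepsilon m/2.\tag{10}$$

Let $\ell_j=m^j$, and let $\chi_j$ be given by Lemma 6 for $(m,\ell_j)$.

An element $u\in\mathcal U$ consists of a string $a\in\mathcal A^m$ whose letters all have the same type, together with identifiers $k_j,k_j'\in\{0,1\}^m$ for $j\le J$. Put

$$y(u)=(q(a),k_1,\dots,k_J),\qquad\alpha_j=(k_j,\varphi_j(a)),\qquad\alpha_j'=(k_j',\psi_j(a)).$$

An element $v\in\mathcal V$ consists of strings $\beta_j,\beta_j'\in\{0,1\}^{2\ell_j}$ for $j\le J$. Let $\zeta_j$ be the first half of $\beta_j$ and $\zeta_j'$ the second half of $\beta_j'$. Put

$$z(v)=(\zeta_j,\zeta_j')_{j\le J},\qquad f(u,v)=\big(\chi_j(\alpha_j,\beta_j),\ \chi_j(\alpha_j',\beta_j')\big)_{j\le J}.$$

The maps $y$ and $z$ are onto the sets of all binary strings of the relevant lengths, so $L$ is an integer. Every choice above is computable from $\mathcal M$ and $g$.

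### 5.2 If $\mathcal M$ halts

Take $n$, $\Gamma$ and the permutations $\sigma_j$ from Lemma 7. Given $Y^n$, apply $\Gamma$ separately in each of the $m$ positions. This produces strings $a_1,\dots,a_n\in\mathcal A^m$, each of a single type. Set

$$k'_{j,t}=k_{j,\sigma_j(t)},\qquad\beta_{j,t}=(\zeta_{j,t},\zeta'_{j,\sigma_j^{-1}(t)}),\qquad\beta'_{j,t}=(\zeta_{j,\sigma_j(t)},\zeta'_{j,t}).$$

Then $(\alpha'_{j,t},\beta'_{j,t})=(\alpha_{j,\sigma_j(t)},\beta_{j,\sigma_j(t)})$. So the $2Jn$ bits of $F^n$ are equal in fixed pairs, and we have a scheme of rate $J$.

### 5.3 If $\mathcal M$ does not halt

Suppose some $(U^n,V^n)$ has cost $\Delta<(J+g)n$. We construct an $\varepsilon$-solution of length $N=mn$, contradicting Lemma 8.

We drop the superscript $n$. Let $A\in\mathcal A^N$ collect all the letters in $U$, and put $\Phi_j=\varphi_j(A)$ and $\Psi_j=\psi_j(A)$. Let $K_j$ collect the $n$ identifiers $k_{j,t}$. Let $B_j$ collect all $\beta_{j,t},\beta'_{j,t}$ and their $2n$ hash bits. Put $C_j=(B_1,\dots,B_{j-1})$. Then

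$$\Delta\ge I(U;V,F)=\sum_jI(U;B_j|C_j).\tag{11}$$

**Preliminary bounds.** The cost (2) is the sum of $I(U;V,F)$ and the entropy deficits of $Y$ and $Z$ from uniform. The deficit of a substring is at most that of the whole string.

Put $\rho_j=mn-H(K_j|A)$. Then $I(K_j;A)\le\rho_j$, and

$$\sum_j\rho_j\le Jmn-H(K_1,\dots,K_J)+H(A)\le\Delta+mn\log|\mathcal A|.\tag{12}$$

Also $H(C_j)\le n\sum_{i<j}(4m^i+2)\le10n\ell_j/m$. Therefore

$$H\big((\zeta_{j,t},\zeta'_{j,t})_t\mid U,C_j\big)\ge2n\ell_j-\Delta-10n\ell_j/m.\tag{13}$$

**The contribution of one index $j$.** Condition on $\Phi_j$. Then reveal the identifiers $k_{j,t}$ one at a time, followed by the strings $\alpha'_{j,t}$. The chain rule gives

$$I(U;B_j|C_j)\ge\sum_tI(\alpha_{j,t};B_j\mid k_{j,<t},\Phi_j,C_j)+\sum_tI(\alpha'_{j,t};B_j\mid\alpha'_{j,<t},K_j,\Phi_j,C_j).$$

Apply Lemma 6 to each term.

- In the first sum take $\beta=\beta_{j,t}$, $\xi=k_{j,t}$, $r=m$ and $\zeta=\zeta_{j,t}$.
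- In the second take $\beta=\beta'_{j,t}$, $\xi=\alpha'_{j,t}$, $r=2m$ and $\zeta=\zeta'_{j,t}$.

Every conditioning variable is a function of $(U,C_j)$, so (13) bounds the sum of the $\zeta$ entropies from below. We obtain

$$\begin{aligned}I(U;B_j|C_j)\ge{}&\frac{H(K_j|\Phi_j,C_j)}m+\frac{H(\Psi_j|K_j,\Phi_j,C_j)}{2m}\\&-\frac{3\Delta+30n+2n(11+12J\log m)}m .\end{aligned}$$

Since $I(U;C_j)\le\Delta$,

$$H(K_j|\Phi_j,C_j)\ge mn-\rho_j-\Delta,\qquad H(\Psi_j|K_j,\Phi_j,C_j)\ge H(\Psi_j|\Phi_j)-\rho_j-\Delta .$$

Hence

$$I(U;B_j|C_j)\ge n+\frac{H(\Psi_j|\Phi_j)-3\rho_j}{2m}-n\eta_m.\tag{14}$$

**The dependencies nearly hold.** Let $\mathsf H=\sum H(\psi(A)|\varphi(A))$, summed once over each dependency. Sum (14) over $j$ and use (10)–(12):

$$(J+g)n>Jn+\frac{T\,\mathsf H}{2m}-\frac32n\log|\mathcal A|-\frac n2 .$$

By the choice of $T$, this gives $\mathsf H\le\varepsilon N/8$.

**Making them hold exactly.** For $a$ in the support of $A$, define

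$$\Lambda(a)=-\sum_{\varphi\to\psi}\log\Pr[\psi(A)=\psi(a)\mid\varphi(A)=\varphi(a)].$$

Its mean is $\mathsf H$. So $\Omega_0=\{a:\Lambda(a)\le\varepsilon N/4\}$ has probability at least $1/2$. Consequently

$$2N-\Delta\le H(q(A))\le1+\tfrac12\log|q(\Omega_0)|+N,$$

and $|q(\Omega_0)|\ge2^{2N-2\Delta-2}$. Keep one member of $\Omega_0$ for each question in $q(\Omega_0)$.

For each dependency and each value of $\varphi(A)$, independently draw one value of $\psi(A)$ from its conditional law. Retain the members that agree with all the draws. A member $a$ is retained with probability $2^{-\Lambda(a)}\ge2^{-\varepsilon N/4}$. So some outcome retains at least that fraction, and on the retained set every dependency holds exactly.

Finally, there are at most $|\mathcal A|^n$ type sequences, because the type is constant on each group of $m$ letters. Keep only the members with the most common one. By (10), the number of remaining questions is at least

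$$2^{\,2N-2\Delta-2-\varepsilon N/4-n\log|\mathcal A|}\ge2^{(2-\varepsilon)N}.$$

This is an $\varepsilon$-solution of length $N\ge\delta^{-2}$, which Lemma 8 forbids. Hence $\gamma\ge J+g$. This proves Theorem 4 and, by Section 2, Theorem 1. ∎

## References

T-IT denotes *IEEE Transactions on Information Theory*.

- [Ag] M. Agarwal, Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels, arXiv:1804.05977.
- [BCHKS] M. Bellare, D. Coppersmith, J. Håstad, M. Kiwi, M. Sudan, Linearity testing in characteristic two, T-IT 42 (1996).
- [BCLV] L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, The Aldous–Lyons conjecture I: Subgroup tests, arXiv:2408.00110.
- [BCV] L. Bowen, M. Chapman, T. Vidick, The Aldous–Lyons conjecture II: Undecidability, arXiv:2501.00173.
- [BLR] M. Blum, M. Luby, R. Rubinfeld, Self-testing/correcting with applications to numerical problems, *J. Comput. Syst. Sci.* 47 (1993).
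- [BZ] M. Benammar, A. Zaidi, Rate-distortion function for a Heegard–Berger problem with two sources and degraded reconstruction sets, arXiv:1508.06434.
- [CG] B. Chor, O. Goldreich, Unbiased bits from sources of weak randomness and probabilistic communication complexity, *SIAM J. Comput.* 17 (1988).
- [Co] T. Cover, Broadcast channels, T-IT 18 (1972).
- [EC] A. El Gamal, T. Cover, Achievable rates for multiple descriptions, T-IT 28 (1982).
- [EP] D. Elkouss, D. Pérez-García, Memory effects can make the transmission capability of a communication channel uncomputable, *Nature Commun.* 9 (2018).
- [FS] J. Fox, B. Sudakov, Dependent random choice, *Random Struct. Algorithms* 38 (2011).
- [FV] U. Feige, O. Verbitsky, Error reduction by parallel repetition: a negative result, *Combinatorica* 22 (2002).
- [GA] A. Gohari, V. Anantharam, Evaluation of Marton's inner bound for the general broadcast channel, T-IT 58 (2012).
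- [HB] C. Heegard, T. Berger, Rate distortion when side information may be absent, T-IT 31 (1985).
- [HK] T. S. Han, K. Kobayashi, A new achievable rate region for the interference channel, T-IT 27 (1981).
- [HLL] M. Huang, Y. Liu, Y. Liu, Sub-optimality of Marton's inner bound for the two-receiver broadcast channel, arXiv:2608.19869.
- [JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, MIP\*=RE, arXiv:2001.04383.
- [KY] L. Kühne, G. Yashfe, On entropic and almost multilinear representability of matroids, arXiv:2206.03465.
- [Li] C. T. Li, Undecidability of network coding, conditional information inequalities, and conditional independence implication, T-IT 69 (2023).
- [Ma] K. Marton, A coding theorem for the discrete memoryless broadcast channel, T-IT 25 (1979).
- [NXY] C. Nair, L. Xia, M. Yazdanpanah, Sub-optimality of Han–Kobayashi achievable region for interference channels, *Proc. ISIT* (2015).
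- [TOW] R. Timo, T. Oechtering, M. Wigger, Source coding problems with conditionally less noisy side information, arXiv:1212.2396.
- [UW] S. Unal, A. B. Wagner, Vector Gaussian rate-distortion with variable side information, arXiv:1612.03455.
- [Wa] S. Watanabe, The rate-distortion function for product of two sources with side-information at decoders, arXiv:1105.2864.
- [ZB] Z. Zhang, T. Berger, New results in binary multiple descriptions, T-IT 33 (1987).
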